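\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbf A}
\renewcommand{\P}{\mathbf P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Hb}{\overline H{}^3_{\ell}}
\newcommand{\QZ}{\Q_\ell/\Z_\ell}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem*{main}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Unramified cohomology of Fano hypersurfaces]
{Third unramified cohomology group of Fano hypersurfaces: the exceptional primes}
\author{Claude}
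\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge4$ and $3\le d\le n$. We show that the $\ell$-primary unramified cohomology in degree $3$ comes from the ground field, for all smooth hypersurfaces of degree $d$ in $\P^n$ over all fields of characteristic different from $\ell$, if and only if $n\ge6$ or $\ell>d$. On quintic fourfolds, classes of order $3$, $4$ and $5$ already occur over the complex numbers.
\end{abstract}

\maketitle

Let $k$ be a field, $\ell$ a prime number invertible in $k$, and $X\subset\P^n_k$ a smooth Fano hypersurface, so that its degree $d$ is at most $n$. We write $H^3_{nr}(X,\QZ(2))$ for $H^0_{\rm Zar}(X,\mathcal H^3(\QZ(2)))$, and we set
$$\Hb(X)=\Coker\big[H^3(k,\QZ(2))\to H^3_{nr}(X,\QZ(2))\big].$$
When $k$ has cohomological dimension at most $2$, this is the whole unramified cohomology group. When $k=\C$, it is the $\ell$-primary part of the group of integral Hodge classes of degree $4$ modulo algebraic classes \cite[Thm.~1.1]{CTV}.

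Colliot-Th\'el\`ene \cite{CT2} proved that $\Hb(X)=0$ if $k$ is algebraically closed and $n\ne5$, and if $k$ is finite and $n\neq4,5$. He also treated cubic threefolds over finite fields and, building on \cite{V2} and \cite{CP}, cubic fourfolds over algebraically closed fields, with mild restrictions on the characteristic. Further Fano threefolds over finite fields are dealt with by Scavia and Suzuki \cite{SS}, and cubic threefolds over the function field of a complex curve by Colliot-Th\'el\`ene and Pirutka \cite{CTP}. Over more general fields, there are results for quadrics \cite{KRS}, for generic diagonal hypersurfaces \cite{CTS}, and, when $n\ge6$, for hypersurfaces obtained by base change from $\C$ \cite[Thm.~5.6]{CT1}.

Here we make no assumption on the ground field, and we find the exact range in which the vanishing holds.

\begin{main}
Let $n\ge4$, let $3\le d\le n$, and let $\ell$ be a prime. The following are equivalent:

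{\rm(a)} $\Hb(X)=0$ for every field $k$ of characteristic different from $\ell$ and every smooth hypersurface $X\subset\P^n_k$ of degree $d$;

{\rm(b)} $n\ge6$ or $\ell>d$.

\noindent For $n=d=5$, the equivalence remains true if {\rm(a)} is only required for $k=\C$.
\end{main}

That (b) implies (a) is Theorem \ref{vanishing}, whose proof is short. Most of the paper is devoted to a precise form of the converse. For $n\in\{4,5\}$ and \emph{every} positive integer $m\le d$, we construct a smooth hypersurface of degree $d$ in $\P^n$ over $\C(t_1,\dots,t_{5-d})$ with a class of order $m$ in $H^3_{nr}(X,\Q/\Z(2))$. This is done in the following cases, which imply the others:

(i) $n=d=m=5$ (Theorem \ref{five}). The example is explicit and defined over $\Q$, and it has an analogue in each characteristic other than $5$ and $41$;

(ii) $n=d=5$ and $m=3,4$, with $k=\C$ (Theorem \ref{threefour});

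(iii) $n=4,5$, $d=4$ and $m=3,4$, with $k=\C(t)$ (Theorem \ref{twisted});

(iv) $n=4,5$, $d=3$ and $m=2,3$, with $k=\C(t_1,t_2)$ (Theorem \ref{twisted}).

Let $e(n,d)$ be the least positive integer which kills all the groups $\Hb(X)$ for given $n$ and $d$. Thus $e(n,d)=1$ for $n\ge6$, while for $n=4,5$ the integer $e(n,d)$ is a multiple of $\lcm(1,\dots,d)$ and divides Roitman's bound $d!$. This determines $e(n,3)=6$, and it determines $e(n,4)$ and $e(5,5)$ up to a factor $2$. We have not been able to remove this factor; see Remark \ref{open}.

Non-algebraicity is proved by specialization of cycles, a method which goes back to Koll\'ar \cite{Ko}. In every case the obstruction comes from the toric variety $w^m=u_1\cdots u_r$. The main difficulty is to produce Hodge classes which it detects. In case (i) they are forced by a symmetry. In case (ii) we break the quintic into two pieces, and find Hodge loci which reach this degeneration by applying the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT} to each piece. The idea of obtaining Hodge loci from that theorem is due to Eterovi\'c and Scanlon \cite{ES} and to Khelifa and Urbanik \cite{KU}.

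\section{Some preliminaries}

We begin with known facts.

\begin{prop}\label{facts}
Let $W$ be a smooth variety over a field $k$.

{\rm(i)} After inverting the characteristic exponent of $k$, there is a functorial exact sequence
$$0\to CH^2(W)\to H^4_{\et}(W,\Z(2))\to H^3_{nr}(W,\Q/\Z(2))\to0.$$

{\rm(ii)} If $k$ is algebraically closed, the torsion subgroup of the cokernel of $CH^2(W)\otimes\Z_\ell\to H^4(W,\Z_\ell(2))$ is a quotient of $H^3_{nr}(W,\QZ(2))$.

{\rm(iii)} If $W$ is a Fano hypersurface of degree $d$, then $d!$ kills $\Hb(W)$. If moreover $k=\C$, every integral Hodge class of degree $4$ on $W$ has a non-zero algebraic multiple.
\end{prop}

\begin{proof}
For (i) and (ii), see \cite[Prop.~2.9, Thm.~1.1]{K} and \cite[Thm.~2.2]{CTK}. Statement (iii) follows, as in \cite{BS}, from Roitman's decomposition of $d!$ times the diagonal, which holds over any field (\cite{R}; see \cite{CL}).
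\end{proof}

For $r,m\ge2$, let $U_{r,m}$ be the open subset of the affine hypersurface $w^m=u_1\cdots u_r$ on which at most one $u_i$ vanishes. It is a smooth toric variety without orbits of codimension $2$. Since orbit closures generate its Chow groups, $CH^2(U_{r,m})=0$ over any field. Over $\C$, let $D\subset U_{r,m}$ be the set of points with real non-negative coordinates, with a chosen orientation. Let $\zeta$ be the automorphism which multiplies $w$ by $e^{2\pi i/m}$. Then $D-\zeta D$ is a locally finite $r$-cycle.

\begin{lem}\label{toric}
There is a class $\eta\in H_r(U_{r,m},\Z/m)$ with $\eta\cdot(D-\zeta D)=1$.
\end{lem}

\begin{proof}
Let $N=\Z^r$, with basis $e_1,\dots,e_r$. The torus $T$ of $U=U_{r,m}$ has cocharacter lattice $N'=\{(a_i)\in N:\sum a_i\equiv0\bmod m\}$, and the rays of the fan are generated by the $me_i$. The orbit $u_i=0$ has cocharacter lattice $N'/\Z me_i=N/\Z e_i$. The localization sequence in Borel--Moore homology therefore reads
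$$H^{BM}_{r+1}(T)=N'\to\bigoplus_iN/\Z e_i\to H^{BM}_r(U)\to H_r^{BM}(T)=\Z,$$
where the first map is given by the projections. Its cokernel is a direct summand of $H_r^{BM}(U)$. The map $N\to\bigoplus N/\Z e_i$ is split injective because $r\ge2$. Hence $N/N'\simeq\Z/m$, which is generated by $e_1$, is a direct summand of $H^{BM}_r(U)=H^r(U,\Z)$.

The path $\exp(2\pi i\lambda e_1)$, $0\le\lambda\le1$, joins $1$ to $\zeta$ in $T$. Sweeping $D$ along it shows that $D-\zeta D$ is homologous, up to sign, to the cycle swept out by $\partial D$. That cycle is the image of $e_1$ in $\bigoplus N/\Z e_i$. So $D-\zeta D$ has order $m$ in $H^r(U,\Z)/m$, which is a subgroup of ${\rm Hom}(H_r(U,\Z/m),\Z/m)$.
\end{proof}

Now let $V$ be a variation of Hodge structure with types $(3,1)$, $(2,2)$, $(1,3)$ on a complex manifold $B$, and put $h=h^{3,1}$. Locally on $B$, a flat real class $\gamma$ is of type $(2,2)$ exactly where $\gamma\in F^2$. This condition consists of $h$ holomorphic equations, which are linear in $\gamma$. We call a pair $(b,\gamma)$ \emph{typical} if this locus contains $b$ and has codimension $h$ at $b$. The next lemma is a form of Green's argument \cite[\S5.3.4]{V0}. Its use for producing integral classes in a given congruence class follows \cite{V1}.

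\begin{lem}\label{cone}
Suppose that $B$ is a ball and that a typical pair $(b,\mu)$ exists. Then every coset of a subgroup of finite index in $V_\Z$ contains a class $\alpha$ such that $(b',\alpha)$ is typical for some $b'\in B$.
\end{lem}

\begin{proof}
Choose a small $h$-dimensional ball $\Sigma\subset B$ through $b$, on whose closure $b$ is the only solution of the $h$ equations for $\mu$. For $\gamma$ close to $\mu$, the equations for $\gamma$ have a finite non-empty set of solutions in $\Sigma$, and each solution gives a typical pair. This property of $\gamma$ is invariant under scaling, so it holds on a non-empty open cone in $V_\R$. Such a cone meets every coset of a subgroup of finite index.
\end{proof}

The following is a special case of the arguments of \cite{ES} and \cite{KU}.

\begin{lem}\label{AS}
Suppose that $V$ is a polarized integral variation of rank at least $5$ on a smooth connected quasi-projective variety $B$, with $h>0$. Suppose that the monodromy is Zariski dense in $O(V)$, and that the period map has generic rank at least $h$. Then, for very general $b\in B$, there is a typical pair $(b,\mu)$.
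\end{lem}

\begin{proof}
Let $b$ be a Hodge generic point at which the period map has maximal rank. Since the period map is not constant, there is a real class $\mu\ne0$ of type $(2,2)$ at $b$. In the compact dual of the period domain, the condition $\mu\in F^2$ defines an algebraic subvariety $Z$ of codimension $h$. Suppose that its inverse image under the local period map has a component of codimension less than $h$ through $b$.

The Ax--Schanuel theorem \cite[Thm.~1.1]{BT} says that such a component lies in a weakly special subvariety $Y\ne B$. This means that $Y$ is irreducible, and maximal among the subvarieties with the same connected algebraic monodromy group $H_Y$; see \cite[\S2]{KU}. In particular $H_Y\ne SO(V)$. As $Y$ contains a Hodge generic point, $H_Y$ is normal in $SO(V)$ \cite[Thm.~1]{An}, hence trivial. So $Y$ lies in a fibre of the period map. But the fibre has codimension at least $h$ at $b$, a contradiction.
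\end{proof}

\section{Fano hypersurfaces in $\P^n_k$, $k$ arbitrary, $n\ge6$}

\begin{theo}\label{vanishing}
Let $X\subset\P^n_k$ be a smooth hypersurface of degree $d\le n$ over a field $k$ of characteristic different from $\ell$. If $n\ge6$ or $\ell>d$, the map
$$H^3(k,\QZ(2))\to H^3_{nr}(X,\QZ(2))$$
is surjective.
\end{theo}

\begin{proof}
The case $\ell>d$ is Proposition \ref{facts}(iii). Let $n\ge6$. Write $H^i(-)$ for $H^i_{\et}(-,\Z_{(\ell)}(2))$, and let $C$ be the cone of the restriction map
$$R\Gamma_{\et}(\P^n_k,\Z_{(\ell)}(2))\to R\Gamma_{\et}(X,\Z_{(\ell)}(2)).$$
By the weak Lefschetz theorem and the Hochschild--Serre spectral sequence, $C\otimes^L\Z/\ell$ has no cohomology in degrees $\le4$. So the group $H^4(C)$ in the exact sequence
$$H^4(\P^n_k)\to H^4(X)\to H^4(C)\to H^5(\P^n_k)\to H^5(X)$$
is divisible.

Let $H$ be the hyperplane class. The motivic cohomology group $H^4(\P^n_k,\Q(2))$ is spanned by $H^2$, and $H^5(\P^n_k,\Q(2))=0$. Hence
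$$H^5(\P^n_k)=H^4(k,\QZ(2))\oplus H^2(k,\QZ(1))\cdot H,$$
and this group restricts isomorphically to any $k$-line. Since $d\le n$, the hypersurface $X$ contains a line over some finite extension $k'$ of $k$. The kernel of $H^5(\P^n_k)\to H^5(X)$ is therefore killed by $[k':k]$. It is also a quotient of $H^4(C)$, so it is zero.

Thus the cokernel of $H^4(\P^n_k)\to H^4(X)$ is divisible. By Proposition \ref{facts}(i), and because $\Hb(\P^n_k)=0$, it surjects onto $\Hb(X)$. The latter group is killed by $d!$, hence vanishes.
\end{proof}

\begin{rema}
If $X$ has a rational point, the map is an isomorphism. This confirms the expectation expressed in \cite[Remarque 2.2]{CT2}.
\end{rema}

\section{Quintic hypersurfaces in $\P^5_k$, $k$ algebraically closed, $\ell=5$}

We first describe the obstruction used in this section and the next. Fix $m\in\{3,4,5\}$. For a quintic form $F$ in $x_0,\dots,x_4,y$, let $X_F\subset\P^5$ be its zero locus. Put
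$$\Phi=x_0^{5-m}y^m-x_0x_1x_2x_3x_4.$$
Over $\C$, the smooth locus of the chart $x_0=1$ of $X_\Phi$ is $U=U_{4,m}$. The class $\eta$ of Lemma \ref{toric} is carried by a compact subset of $U$. So, for $F$ in a small ball $\cN$ centred at $\Phi$, it deforms to a class $\eta_F\in H_4(X_F^{\rm sm},\Z/m)$. We say that $F\in\cN$ is \emph{good} if $\eta_F\cdot Z=0$ for every algebraic surface $Z\subset X_F$.

\begin{prop}\label{obstruction}
{\rm(i)} If $F\in\cN$ and $X_F$ is smooth, the map $\rho:H^4(X_F,\Z)\to\Z/m$ given by evaluation on $\eta_F$ is surjective.

{\rm(ii)} The form $\Phi$ is good. If one member of a holomorphic family of forms in $\cN$, parametrized by a disc, is good, then all members but countably many are good.
\end{prop}

\begin{proof}
(i) The smooth hypersurfaces form a connected subset of $\cN$, so it is enough to treat one of them. For small $\varepsilon>0$, consider $F_\varepsilon=\Phi+\varepsilon\sum x_i^5$. In the chart $x_0=1$ its equation is
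$$y^m=x_1x_2x_3x_4-\varepsilon(1+x_1^5+x_2^5+x_3^5+x_4^5).$$
Let $D_\varepsilon$ be the set of solutions with real non-negative coordinates. The function $(1+x_1^5+\dots+x_4^5)/x_1x_2x_3x_4$ is proper and strictly convex in the variables $\log x_i$, with minimum $5$. Hence $D_\varepsilon$ is compact and lies in the smooth locus of $X_{F_\varepsilon}$, and $D_\varepsilon-\zeta D_\varepsilon$ is a compact $4$-cycle there.

Near a point of $D$, the function $y$ and three non-vanishing $x_i$ are coordinates on all these hypersurfaces. In these coordinates $D_\varepsilon$ is given by the same inequalities as $D$. All limit points of the $D_\varepsilon$ in $U$ lie in $D$. It follows that $\eta_{F_\varepsilon}\cdot(D_\varepsilon-\zeta D_\varepsilon)=1$. Being compact, the cycle deforms to the smooth hypersurfaces near $X_{F_\varepsilon}$, with the same intersection number.

(ii) The first assertion holds because $CH^2(U)=0$. The relative Hilbert scheme, pulled back to the disc, has countably many irreducible components, each proper over the disc. Discard the images of those which do not surject. A surface in one of the remaining fibres belongs to a connected flat family which reaches the good fibre. The intersection number with $\eta_F$ is constant in this family.
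\end{proof}

The pencil of quintic threefolds which appears below, and its symmetry of order $41$, are familiar from mirror symmetry \cite{DGJ}.

\begin{theo}\label{five}
Let $k$ be an algebraically closed field, with a valuation $v$ whose residue characteristic is neither $5$ nor $41$. Let $t\in k^*$ satisfy $v(t)>0$. Then the hypersurface $X\subset\P^5_k$ given by
$$y^5-x_0x_1x_2x_3x_4+t(x_0^4x_1+x_1^4x_2+x_2^4x_3+x_3^4x_4+x_4^4x_0)=0$$
is smooth, and $H^3_{nr}(X,\Q_5/\Z_5(2))\ne0$.
\end{theo}

One may take $t=2$ and $k=\overline\Q$ or $\C$. In characteristic $p\neq5,41$, one may take any $t$ transcendental over $\mathbb F_p$.

\begin{proof}
We first check that the equation defines a smooth hypersurface over any field in which $205\,t(1-5^5t^5)\ne0$. Put $\pi=x_0\cdots x_4$ and $M_i=x_i^4x_{i+1}$, with $i\in\Z/5$. At a singular point, $y=0$ and $t(4M_i+M_{i-1})=\pi$ for all $i$. Since $4^5+1=5^2\cdot41$, this gives $M_i=\pi/5t$. The identity $\prod M_i=\pi^5$ then gives $\pi=0$, so all the $M_i$ vanish. Thus no two consecutive coordinates $x_i$ are non-zero. If $x_i\neq0$, the derivative with respect to $x_{i+1}$ equals $tx_i^4\ne0$, a contradiction.

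Let $G=\mu_{41}$ act on $x_0,\dots,x_4$ with weights $1,37,16,18,10$, and trivially on $y$. This action has determinant $1$ and preserves the equation. Modulo $41$, the sums of two of the five weights are
$$2,6,11,12,14,17,19,20,26,28,32,33,34,36,38.$$
None of these is zero, or opposite to a weight, or opposite to another such sum. So $y^4$ is the only invariant monomial of degree $4$, and it lies in the Jacobian ideal. Over $\C$, Griffiths' description of $H^{3,1}$ as the degree $4$ part of the Jacobian ring gives $(H^{3,1})^G=0$. Hence all $G$-invariant classes of degree $4$ are Hodge classes. By Proposition \ref{facts}(iii), and by specialization from the geometric generic member of the pencil in characteristic zero, $H^4(X,\Q_5(2))^G$ is spanned by algebraic classes. By Proposition \ref{facts}(ii), it remains to find a non-algebraic class in $H^4(X,\Z_5(2))^G$.

Let $\Lambda=\Z[1/205,\mu_{205}]$. The valuation ring $\cO_v$ is strictly henselian. Choose a map $\Lambda[T]\to\cO_v$ with $T\mapsto t$. Let $\mathcal S$ be the strict localization of $\Spec\Lambda[T]$ at the image of the closed point, so that $\Spec\cO_v$ maps to $\mathcal S$. Our pencil gives a proper family $\mathcal X\to\mathcal S$. Its closed fibre is $X_\Phi$, with $m=5$, and it is smooth over the connected scheme $\mathcal S[1/T]$. For a geometric point $s$ of $\mathcal S[1/T]$, proper base change gives a map
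$$c_s:H^4_c(U,\Z/5)\to H^4(X_\Phi,\Z/5)=H^4(\mathcal X,\Z/5)\to H^4(\mathcal X_s,\Z/5),$$
whose kernel does not depend on $s$. Since $U$ is stratified by split tori over $\Lambda$, the groups $H^4_c(U,\Z/5)$ form a local system on $\Spec\Lambda$. So for generic $s$ the map $c_s$ is identified with its complex analogue. That analogue sends $\eta$ to $\eta_F$, which is non-zero by Proposition \ref{obstruction}(i).

We thus obtain a non-zero class $\xi\in H^4(X,\Z/5)$ coming from $H_c^4(U,\Z/5)$. It is $G$-invariant, because $G$ acts on $U$ through the torus, which is connected. It is orthogonal to every surface in $X$: the surface extends to a flat family over $\cO_v$, whose special fibre has class zero in $CH^2(U)=0$. Finally, $H^*(X,\Z_5)$ is torsion free and $|G|$ is prime to $5$, so the intersection form on $H^4(X,\Z_5(2))^G/5=H^4(X,\Z/5(2))^G$ is perfect. Some invariant class therefore pairs non-trivially with $\xi$, and that class is not algebraic.
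\end{proof}

\section{Quintic hypersurfaces in $\P^5_\C$, $\ell=2$ and $\ell=3$}

\begin{theo}\label{threefour}
Let $m=3$ or $m=4$. There is a smooth quintic hypersurface $X\subset\P^5_\C$ such that $H^3_{nr}(X,\Q/\Z(2))$ contains an element of order $m$.
\end{theo}

The proof requires some notation and three lemmas. Give the variables $x_0,x_1,x_2,x_3,x_4,y$ the weights
$$-m,\ 0,\ 0,\ 0,\ m,\ 5-m.$$
Let $F_j$ be the component of weight $j$ of a quintic form $F$. Write $F=F_-+F_0+F_+$ according to the sign of the weight, and let $\cP_-,\cP_0,\cP_+$ be the corresponding spaces of forms. Note that $\Phi\in\cP_0$. In the chart $x_0=1$, with origin $o$, give $x_1,x_2,x_3,x_4,y$ the degrees $m,m,m,2m,5$. Then $F_j$ is quasi-homogeneous of degree $5m+j$, and $F_0=cy^m+s(x_1,\dots,x_4)$.

We only consider those $F_0$ for which $o$ is an isolated critical point, and for which the restriction to $x_4=y=0$, a form in $x_1,x_2,x_3$, defines a smooth plane curve. These are open conditions, satisfied by
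$$F_0^*=x_0^{5-m}y^m+x_0^2x_1x_4^2+x_1^5+x_2^5+x_3^5.$$
By the Thom--Sebastiani theorem, each eigenvalue of the monodromy of $F_0$ at $o$ is the product of a non-trivial $m$-th root of unity and a fifth root of unity. It is therefore different from $1$, and the link $L$ of the singularity is a rational homology sphere.

Fix $F_0$, and put
$$X_+=\{F_0+F_+=0\}\setminus\{o\}\subset\P^5,\qquad X_-=\{F_0+F_-=0,\ x_0=1\}\subset\A^5.$$
Let $\widetilde X_+$ be the weighted blow-up at $o$ of the closure of $X_+$. Let $\widetilde X_-$ be the closure of $X_-$ in $\P(m,m,m,2m,5,1)$. We regard both as Deligne--Mumford stacks. Both are smooth along their boundary, which is the smooth stack $\{F_0=0\}\subset\P(m,m,m,2m,5)$.

Let $B_\pm\subset\cP_\pm$ be the open set over which $X_\pm$, or equivalently $\widetilde X_\pm$, is smooth. The base locus of $\cP_+$ is $x_4=y=0$, and every $X_+$ is smooth along it by our condition on $F_0$. So $B_+$ is non-empty by Bertini's theorem, and clearly so is $B_-$. Since $L$ is a rational homology sphere, $H^4_c(X_\pm,\Q)=H^4(X_\pm,\Q)$, and this group is pure of weight $4$. Let $V_-=H^4(X_-,\Q)$. Let $V_+\subset H^4(X_+,\Q)$ be the orthogonal complement of the square $H^2$ of the hyperplane class. These are variations of Hodge structure on $B_\pm$, polarized by the intersection form. We put $h_\pm=h^{3,1}(V_\pm)$.

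For $b=(F_+,F_-)\in B_+\times B_-$ and $u\in\C$, set
$$F(b,u)=\sum_ju^{|j|}F_j,\qquad\text{so that }F(b,0)=F_0.$$

\begin{lem}\label{limit}
Let $B\subset B_+\times B_-$ be a small ball and $\Delta$ a small disc around $0$. For $b\in B$ and $u\in\Delta\setminus\{0\}$, the hypersurface $X_{F(b,u)}$ is smooth. The variation of Hodge structure $H^4(X_{F(b,u)},\Z)$ extends to $B\times\Delta$. Its restriction to $u=0$, with rational coefficients, is $\Q H^2\oplus V_+\oplus V_-$. In particular $V_\pm^{4,0}=0$ and $h_++h_-=120$.
\end{lem}

\begin{proof}
Put $t=u^2$. Rescaling the variables transforms $F(b,u)$ into
$$F_0+F_++\sum_{j<0}t^{|j|}F_j.$$
In the total space of this family over the $t$-line, make the weighted blow-up of the point $(o,0)$, giving $t$ the degree $1$. The result is a smooth stack near the central fibre. That fibre is the reduced normal crossing divisor formed by $\widetilde X_+$ and $\widetilde X_-$, glued along their boundaries. So the nearby fibres $X_t$ are smooth, and they are obtained by gluing $X_+$ and $X_-$ along $L$. As $L$ is a rational homology sphere, the map
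$$H^4_c(X_+,\Q)\oplus H^4_c(X_-,\Q)\to H^4(X_t,\Q)$$
is bijective. It factors through the cohomology of the central fibre. Hence the monodromy is trivial, and the map is an isomorphism onto the limit mixed Hodge structure \cite{St2}. A period map without monodromy extends holomorphically across $u=0$ \cite[Thm.~9.5]{G}, and its values there are the limit structures. Finally, a smooth quintic fourfold has $h^{4,0}=0$ and $h^{3,1}=120$.
\end{proof}

\begin{lem}\label{rank}
For general $F_0$, the period map of $V_\pm$ on $B_\pm$ has generic rank at least $h_\pm$, and $h_\pm\ge27$.
\end{lem}

\begin{proof}
The stacks $\widetilde X_\pm$ form smooth proper families when $F_0$ also varies. By semicontinuity, we may take $F_0=F_0^*$ and work at one point of $B_\pm$.

\smallskip
\emph{The variation $V_-$.} Take $F_-=-x_0^5$, so that $\widetilde X_-$ is given by $F_0^*=z^{5m}$ with $\deg z=1$. Its Jacobian ring is $R=Q[y,z]/(y^{m-1},z^{5m-1})$, where
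$$Q=\C[x_1,\dots,x_4]/(x_1x_4,\ x_4^2+5x_1^4,\ x_2^4,\ x_3^4).$$
By \cite{St1}, $V_-^{3,1}=R_{5m-6}$ and $V_-^{2,2}=R_{10m-6}$, and the differential of the period map is given by multiplication. The monomials $x_1^ax_2^bx_3^c$ and $x_4x_2^bx_3^c$, with $a\le4$ and $b,c\le3$, form a basis of $Q$. Let $Q_i$ be the part of degree $mi$. The dimensions of $Q_0,\dots,Q_4$ are $1,3,7,12,16$. Adding the dimensions of the spaces $y^jQ_i$ with $mi+5j\le5m-6$, we find
$$h_-=23+4=27\quad(m=3),\qquad h_-=23+11+4=38\quad(m=4).$$
Hence $h_+=93$ and $h_+=82$ respectively.

Consider the deformations $Pz^{m(5-i)}$ with $P\in Q_i$ and $1\le i\le4$. They span a space of dimension $38$. Multiply them by the elements $Mz^{2m-6}$ of $R_{5m-6}$, where $M$ is a cubic monomial in $x_1,x_2,x_3$. The exponent of $z$ in the product is at most $6m-6$, which is less than $5m-1$. Multiplication by $M$ sends the basis monomials of $Q$ which it does not kill to distinct basis monomials. No basis monomial in $Q_1,\dots,Q_4$ is killed by all the $M$. So the rank is at least $38$.

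\smallskip
\emph{The variation $V_+$.} Take for $F_+$ a general linear combination of $x_4^5$ and $y^5$. By Bertini's theorem it lies in $B_+$. Put $F=F_0^*+F_+=x_2^5+x_3^5+F'(x_0,x_1,x_4,y)$, and let $J$ be the Jacobian ideal of $F$. Let $P\in\cP_+$ be in the kernel of the differential of the period map. We claim that
\begin{equation}\label{kernel}
PA\in J\quad\text{for every quartic form }A(x_1,x_2,x_3).
\end{equation}

Let $e\in H^1(X_+,T_{X_+}(-5))$ be the class of the normal bundle sequence. Since $K_{X_+}=\cO(-1)$, we have a class $Ae\in H^1(X_+,\Omega^3)$. In the chart $x_0=1$, the form $A\,dx_1\cdots dx_4\,dy/F^2$ has weighted order $4m+(5m+5)-10m>0$ at $o$. So it has no pole along the exceptional divisor of the weighted blow-up. Thus $A$ extends to a section of the tensor product of the canonical and normal bundles of $\widetilde X_+$, and $Ae$ extends to a class in $H^1(\widetilde X_+,\Omega^3)=V_+^{3,1}$. By assumption, the Kodaira--Spencer class of $P$ kills this class. On $X_+$ the Kodaira--Spencer class is $\pm Pe$. Hence $PAe^2=0$ in $H^2(X_+,\Omega^2)$.

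The closure $X_F$ of $X_+$ has depth $4$ at $o$. So removing $o$ does not change $H^0$ or $H^1$ of a vector bundle. Moreover $H^i(X_F,\cO(j))=0$ for $1\le i\le3$ and all $j$. The Euler sequence then shows that $H^1(X_+,\wedge^2T_{\P^5}(-1))=0$, and that all sections of $T_{\P^5}(4)$ on $X_+$ are polynomial vector fields. The exact sequence
$$0\to\wedge^2T_{X_+}(-1)\to\wedge^2T_{\P^5}(-1)|_{X_+}\to T_{X_+}(4)\to0$$
now gives $PAe=0$ in $H^1(X_+,T_{X_+}(4))$. The normal bundle sequence then gives \eqref{kernel}.

Let $R'$ be the Jacobian ring of $F'$. That of $F$ is $R'[x_2,x_3]/(x_2^4,x_3^4)$. Consider forms $P=\sum M P_M$ of the following kind. Here $M$ runs over the monomials of degree $i\le4$ in $x_2,x_3$ with both exponents at most $3$; there are $1,2,3,4,3$ of them for $i=0,\dots,4$. Each $P_M$ is a combination of monomials of positive weight and of degree $5-i$ in $x_0,x_1,x_4,y$. A monomial $x_0^ax_4^by^jx_1^c$ has positive weight as soon as $b\ge a$ and $(b-a,j)\ne(0,0)$. There are $31,19,11,5,2$ such monomials in degrees $5,4,3,2,1$.

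Suppose that such a $P$ satisfies \eqref{kernel}. If $i\le2$, choose a quartic monomial $A$ such that $AM$ divides $x_2^3x_3^3$. We get $P_M=0$ in $R'$. If $i=3$ or $4$, choose $A=x_1^{i-2}x_2^3x_3^3/M$. We get $x_1^{i-2}P_M=0$ in $R'_3$, hence $P_M=0$. The Jacobian ideal of $F'$ is zero in degrees at most $3$, and has dimension at most $4$ and $16$ in degrees $4$ and $5$. So the rank is at least
$$(31-16)+2(19-4)+3\cdot11+4\cdot5+3\cdot2=104>h_+.\qedhere$$
\end{proof}

\begin{lem}\label{monodromy}
For general $F_0$, the monodromy of $V_\pm$ is Zariski dense in $O(V_\pm)$.
\end{lem}

\begin{proof}
We use Deligne's lemma \cite[\S4.4]{D}: if a subgroup of an orthogonal group contains the reflections in the vectors of one of its orbits, and these vectors span the space, then the subgroup is finite or Zariski dense. Finite monodromy is excluded by Lemma \ref{rank}. So it is enough to find an orbit of vanishing cycles which spans $V_\pm$.

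The space $V_-$ is the cohomology of the Milnor fibre of $F_0$. Since $\cP_-$ contains all affine functions on the chart $x_0=1$, the family contains a morsification. Its vanishing cycles span $V_-$, and form a single orbit up to sign \cite[\S\S2--3]{AGV}.

We turn to $V_+$. The space $\cP_+$ contains the products of $x_4^4$ with all linear forms. If $m=3$, it also contains the products of $y^4$ with all linear forms. If $m=4$, the derivative of $F_0+F_+$ with respect to $x_0$ equals $cy^4$ on $x_4=0$, and $c\neq0$. So in both cases the singular points of the $X_+$ lie in an open subset of $\P^5$ on which $\cP_+$ generates the first jets. The discriminant $\cP_+\setminus B_+$ is thus the image of an affine bundle over this open subset, and is irreducible. It is a hypersurface, since the monodromy is non-trivial. At its general point, $X_+$ has a single singular point, which is a node, because any affine function may be added to the equation in the chart $x_4=1$. The monodromy is therefore generated by the reflections in one orbit of vanishing cycles. The orthogonal complement of this orbit is the space of invariants, and we must show that it is zero.

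Let $\mathcal X_+\subset(\P^5\setminus\{o\})\times\cP_+$ be the total space of the family $X_+$. It is smooth. Apply the global invariant cycle theorem to a smooth compactification of $\mathcal X_+$. Since $V_+$ is pure of weight $4$, every invariant class comes from $H^4(\mathcal X_+,\Q)$. The locus $x_4=y=0$ in $\mathcal X_+$ is irreducible of codimension $2$, with class $H^2$. Its complement is an affine bundle over $\P^5\setminus\P^3$, and so has the homotopy type of $\P^1$. Hence $H^4(\mathcal X_+,\Q)=\Q H^2$, and $V_+$ has no non-zero invariants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threefour}]
Apply Proposition \ref{obstruction}(ii) to a general line through $\Phi$ in $\cP_0$. We obtain a good form $F_0\in\cN$ to which Lemmas \ref{rank} and \ref{monodromy} apply. By Lemma \ref{AS}, there are typical pairs $(b_\pm,\mu_\pm)$ for $V_\pm$.

Take $B$ centred at $(b_+,b_-)$ and $\Delta$ as in Lemma \ref{limit}, small enough that all the forms $F(b,u)$ lie in $\cN$. Let $V$ be the extended variation on $B\times\Delta$. Its lattice $V_\Z$ is constant, and Proposition \ref{obstruction}(i) gives a surjection $\rho:V_\Z\to\Z/m$. The pair $((b_+,b_-),\mu_++\mu_-)$ is typical for the restriction of $V$ to $B\times\{0\}$. By Lemma \ref{cone}, this restriction has a typical pair $(b',\alpha)$ with $\alpha\in V_\Z$ and $\rho(\alpha)=1$.

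Consider the locus in $B\times\Delta$ where $\alpha$ is of type $(2,2)$. It is defined by $120$ equations. Its intersection with $u=0$ has codimension $121$ in $B\times\Delta$ at $(b',0)$. So it contains a holomorphic arc $\tau\mapsto(b(\tau),u(\tau))$ starting at $(b',0)$, with $u(\tau)\ne0$ for $\tau\ne0$. The family $F(b(\tau),u(\tau))$ takes the good value $F_0$ at $\tau=0$. By Proposition \ref{obstruction}(ii), it is good for some $\tau\ne0$.

On the corresponding smooth quintic $X$, the class $\alpha$ is a Hodge class with $\rho(\alpha)=1$, whereas $\rho$ vanishes on algebraic classes. By Proposition \ref{facts}(iii), $\alpha$ has finite order modulo algebraic classes, and this order is a multiple of $m$. We conclude by Proposition \ref{facts}(ii).
\end{proof}

\begin{rema}
The torsion order of a variety kills its non-constant unramified cohomology, and divides that of any generization \cite{CL}. Theorems \ref{five} and \ref{threefour} therefore show that a very general complex quintic fourfold has torsion order $60$ or $120$. Divisibility by $30$ follows from \cite{CL} and \cite{Sch}.
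\end{rema}

\section{Cubic and quartic hypersurfaces in $\P^4_k$ and $\P^5_k$, $k$ a function field}

\begin{theo}\label{twisted}
Let $n\in\{4,5\}$, $d\in\{3,4\}$ and $m\in\{d-1,d\}$. Over $k=\C(t_1,\dots,t_{5-d})$, there is a smooth hypersurface $X'\subset\P^n_k$ of degree $d$ such that $H^3_{nr}(X',\Q/\Z(2))$ contains an element of order $m$. For $n=4$ one may take
$$x_1^d+\dots+x_d^d+\sum_{i=1}^{5-d}t_i\,x_i^{d-m}y_i^m=0.$$
\end{theo}

Put $r=n+1-d$ and $s=x_1^d+\dots+x_d^d$. Let $X^*\subset\P^n_\C$ be the smooth hypersurface defined by
$$F^*=s+\sum_{i=1}^rx_i^{d-m}y_i^m.$$
The group $\mu_m^r$ acts on the $y_i$, and fixes the locus $S=\{s=y_1=\dots=y_r=0\}$. This locus is an elliptic curve if $d=3$, and a K3 surface if $d=4$.

There are classes $c,c'\in H^{d-2}(S,\Z)$ such that $c$ lies in the primitive cohomology, $c'$ is orthogonal to all algebraic classes, and $c\cdot c'=1$. This is clear for $d=3$. For $d=4$, take $c'$ indivisible in the transcendental lattice, choose $c$ with $c\cdot c'=1$, and correct $c$ by a multiple of the class of a line.

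Let $\zeta=(e^{2\pi i/m},1,\dots,1)\in\mu_m^r$. We define a subgroup $G\simeq\mu_m^{5-d}$, a ring $\Lambda$, and an element $\sigma$ of the group ring of $\mu_m^r$ as follows:
$$\begin{array}{llll}
n=4:& G=\mu_m^r,&\Lambda=\Z/m,&\sigma=\sum_{g\in G}g;\\[2pt]
n=5:& G=\{(\zeta_i):\prod\zeta_i=1\},&\Lambda=\Z,&\sigma=(1-\zeta)\sum_{g\in G}g.
\end{array}$$
Under each projection $\mu_m^r\to\mu_m^{r-1}$, the element $\sigma$ maps to zero in $\Lambda[\mu_m^{r-1}]$. So $\sigma\R_{\ge0}^r$ is a $G$-invariant locally finite cycle in $\C^r$ with coefficients in $\Lambda$. Let $\theta\in H^r_G(\C^r,\Lambda)=H^r(BG,\Lambda)$ be its class.

\begin{lem}\label{extend}
The class $c\times\theta\in H^{n-1}(S\times BG,\Lambda)$ is the restriction of a class in $H^{n-1}_G(X^*,\Lambda)$.
\end{lem}

\begin{proof}
Let $s$ vary among the forms for which $X^*$ and $S$ are smooth. The classes $c$ for which the assertion holds form a subgroup stable under monodromy. The primitive cohomology of $S$ is generated by the orbit of one vanishing cycle. So we may assume that $s$ is close to a form with a node at a point where no $x_i$ vanishes, and that $c$ is the corresponding vanishing cycle.

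After multiplying the $y_i$ by units, $X^*$ has the local equation
$$z_1^2+\dots+z_{d-1}^2+y_1^m+\dots+y_r^m=\varepsilon,\qquad\varepsilon>0.$$
Let $D'$ be the compact set of real solutions with all $y_i\ge0$. Then $\sigma D'$ is a $G$-invariant cycle with coefficients in $\Lambda$. Near $y=0$, divide $z$ by $(1-\sum y_i^m/\varepsilon)^{1/2}$. This identifies $X^*$ equivariantly with a product, and $\sigma D'$ with the product of the vanishing sphere and $\sigma\R^r_{\ge0}$. So the class of $\sigma D'$ restricts to $\pm c\times\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twisted}]
Embed $G$ as the $m$-torsion of $T=\mathbb G_m^{5-d}$, and identify $k$ with the function field of $T/G$. For a $G$-stable smooth hypersurface $X\subset\P^n_\C$, let $W=(X\times T)/G$, and let $X'$ be the generic fibre of $W\to T/G$. Since $G$ acts linearly, $X'$ is a smooth hypersurface of the same degree in $\P^n_k$.

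\smallskip
\emph{The case $n=4$.} Take $X=X^*$. Then $X'$ has the equation given in the statement. Lemma \ref{extend} provides a class in $H^3(W,\Z/m)$, hence an element $\xi\in H^3_{nr}(X',\Q/\Z(2))$ killed by $m$. On $T/G$, the class $\theta$ becomes that of the positive real locus, which is $\pm(t_1)\cup\dots\cup(t_r)$. So the restriction of $\xi$ to $S_k$ is the image of $\pm c\cup(t_1)\cup\dots\cup(t_r)$. Its iterated residue along $t_1=0,\dots,t_r=0$ is $\pm c/m\in H^{d-2}(\C(S),\Q/\Z)$. The kernel of $H^{d-2}(S,\Q/\Z)\to H^{d-2}(\C(S),\Q/\Z)$ is zero for $d=3$, and is ${\rm Pic}(S)\otimes\Q/\Z$ for $d=4$. In both cases it is orthogonal to $c'$. So the residue has order $m$, and so does $\xi$.

\smallskip
\emph{The case $n=5$.} Put $w=y_1\cdots y_r$. Let $\mathcal A$ be the space of $G$-invariant forms of degree $d-r=2d-6$. It consists of the constants if $d=3$. If $d=4$, it is spanned by $w$ and the quadratic forms in $x$. For small $A\in\mathcal A$, the hypersurfaces $X_A=\{F^*+wA=0\}$ form a differentiably trivial family of $G$-manifolds containing $S$.

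We first define the obstruction. The map $u_i=y_i^m$, $w=y_1\cdots y_r$ presents $U_{r,m}$ as a free quotient by $G$ of an open subset of $\C^r$. Under the resulting map $U_{r,m}\to BG$, the class $\theta$ pulls back to that of $D-\zeta D$. We regard the class $\eta$ of Lemma \ref{toric} as a homology class of $BG$, and $c'$ as a homology class of $S$. Restriction to $S\times BG$, followed by evaluation on $c'\times\eta$, gives a map
$$\rho:H^4_G(X_A,\Z)\to\Z/m.$$
It is surjective by Lemma \ref{extend}. The equivariant Chow ring of $S$ is generated by $CH^*(S)$ and the Chern classes of characters of $G$ \cite{T}. So $\rho$ vanishes on the image of $CH^2_G(X_A)$, by the choice of $c'$. By the Leray spectral sequence, the kernel of $H^4_G(X_A,\Z)\to H^4(X_A,\Z)$ is $H^4(BG,\Z)+H\cdot H^2(BG,\Z)$, where $H$ is the equivariant hyperplane class. The map $\rho$ vanishes on this kernel too. Thus $\rho$ is defined on the image $\Gamma$ of $H^4_G(X_A,\Z)$, which has finite index in $H^4(X_A,\Z)^G$.

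Next we find a Hodge class. Let $R$ be the Jacobian ring of $F^*$. As $G$ acts with determinant $1$, we have $H^{3,1}(X^*)^G=\mathcal A$. The invariant primitive classes of type $(2,2)$ are the invariant linear forms $\mu$ on $R_{3d-6}$. For such a class, the differential at $A=0$ of the equations $\mu\in F^2$ is, up to a non-zero constant, the bilinear form $(A,A')\mapsto\mu(wAA')$ on $\mathcal A$.

If $d=3$, let $\mu$ be the coefficient of $w$. If $d=4$, let $\mu$ be the sum of the coefficients of $w^2x_3x_4$ and of the six monomials $wx_i^2x_j^2$, $i<j$. None of these monomials is divisible by a monomial occurring in a partial derivative of $F^*$, so $\mu$ is defined on $R_{3d-6}$. The bilinear form is non-degenerate. This is obvious for $d=3$. For $d=4$ its matrix has three blocks: on the four $x_i^2$, the matrix with $0$ on the diagonal and $1$ elsewhere; on $x_3x_4$ and $w$, the matrix $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$; and on the five other $x_ix_j$, the identity.

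Non-degeneracy is a Zariski open condition, so it also holds for some real class $\mu$. The pair $(0,\mu)$ is then typical for the variation $H^4(X_A)^G$. By Lemma \ref{cone}, some $X=X_A$ carries a Hodge class $\alpha\in\Gamma$ with $\rho(\alpha)=1$.

Lift $\alpha$ to $\tilde\alpha\in H^4_G(X,\Z)$. By Proposition \ref{facts}(iii) and averaging over $G$, a multiple $N\tilde\alpha$, with $N>0$, is the class of an invariant cycle. The induced cycle $z\in CH^2(W)$ has class zero in $H^4(W,\Z/N(2))$. So $z=Na$ for some $a\in H^4_{\et}(W,\Z(2))$. Let $\xi\in H^3_{nr}(X',\Q/\Z(2))$ be the image of $a$.

Suppose that $j\xi=0$. By Proposition \ref{facts}(i), $jz=Nz'$ in $CH^2(X')$ for some cycle $z'$. The cohomology of the geometric generic fibre is that of $X$, which is torsion free. So the geometric class of $z'$ is $j\alpha$. On the other hand, the maps
$$CH^2_G(X)=CH^2_G(X\times\A^{5-d})\to CH^2(W)\to CH^2(X')$$
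are surjective. Hence $\rho(j\alpha)=0$, and $m$ divides $j$. A multiple of $\xi$ therefore has order $m$.
\end{proof}

The fields in Theorem \ref{twisted} have cohomological dimension at most $2$, so the classes just constructed are not constant. Together with Theorems \ref{vanishing}, \ref{five} and \ref{threefour}, this proves the theorem of the introduction.

\begin{rema}
For $n=4$, the transcendence degree $5-d$ cannot be lowered. This follows from \cite{CT2} for $d=4$, and from \cite{CTP} for $d=3$.
\end{rema}

\begin{rema}\label{open}
For $d=4$ and $d=5$, the integer $e(n,d)$ equals $d!$ or $d!/2$, according as a class of order $8$ in $\overline H{}^3_2(X)$ does or does not occur. We do not know which is the case. Our methods also do not decide whether $3$-torsion occurs on a quartic fourfold over an algebraically closed field. For quartic and quintic fourfolds over a finite field, they give nothing beyond Roitman's bound.
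\end{rema}

\end{document}
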